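# Lipschitz Extension from Finite Sets: The Optimal Exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\operatorname{ae}(N)$ be the worst-case factor by which the Lipschitz constant must grow when a Banach-space-valued map is extended from $N$ points to an ambient metric space. It is known to lie between constant multiples of $\sqrt{\log N}$ and $\log N/\log\log N$. We prove that $\operatorname{ae}(N)=(\log N)^{1-o(1)}$, so the exponent in the upper bound is optimal. The proof represents an extension by signed weights and tests these weights on a tower of finite graphs, built from polynomials over a finite field. The same exponent follows for doubling spaces, for linear extension operators on real Lipschitz functions, and for the ratio between the two standard relaxations of the 0-extension problem.

## 1. Introduction

A real Lipschitz function on a subset of a metric space extends to the whole space with the same Lipschitz constant. For functions with values in a Banach space this fails, even if the subset is finite. The loss is measured by the absolute extendability constant $\operatorname{ae}(N)$. It is the infimum of all $K$ such that, for every metric space $\mathcal X$ and every Banach space $E$, each 1-Lipschitz map from at most $N$ points of $\mathcal X$ into $E$ has a $K$-Lipschitz extension to $\mathcal X$.

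Johnson and Lindenstrauss (1984) proved $\operatorname{ae}(N)\gtrsim\sqrt{\log N/\log\log N}$, and Johnson, Lindenstrauss and Schechtman (1986) proved $\operatorname{ae}(N)\lesssim\log N$. To our knowledge, the best published bounds are
$$\sqrt{\log N}\ \lesssim\ \operatorname{ae}(N)\ \lesssim\ \frac{\log N}{\log\log N},\tag{1}$$
due to Naor and Rabani (2017) and Lee and Naor (2005), respectively. Naor and Rabani describe the growth of $\operatorname{ae}(N)$ as a major open problem. They also explain why the classical reduction to linear projections cannot give an exponent above $1/2$.

Recent progress concerns the related 0-extension problem. Schwartz and Tur (2021) obtained an integrality gap of order $(\log N)^{2/3}$ for its metric relaxation. Chen and Zhu (2026) obtained a gap of order $(\log N)^{1-\varepsilon}$ for its earthmover relaxation. These results obstruct maps that send every point to a single point of the subset. They do not bound $\operatorname{ae}(N)$ from below, because an extension into a Banach space may average, and may do so with negative weights. Indeed, the cheap fractional solution of Chen and Zhu is an average.

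We construct spaces on which no such averaging helps. Our contributions are as follows:

- We prove that $\operatorname{ae}(N)\ge(\log N)^{1-\varepsilon}$ for every $\varepsilon>0$ and all sufficiently large $N$. This determines the exponent left open in (1).
- We give a criterion for extension lower bounds that applies to signed weights and can be checked one scale at a time.
- We deduce nearly optimal lower bounds for doubling spaces, for linear extension operators, and for the ratio between the earthmover and metric relaxations.

Section 2 introduces signed weights and proves the criterion. Section 3 states the main results, and Section 4 discusses what remains open. The algebraic construction is given, with full proofs, in the Supplementary Material that follows.

## 2. Lipschitz extension with signed weights

### 2.1. Preliminaries: From extensions to weights

Let $(\Omega,d)$ be a finite metric space. As in Călinescu, Karloff and Rabani (2005), attach to every $y\in\Omega$ a new point $y^*$ by an edge of length one, and let $\mathcal X=\Omega\cup\Omega^*$. For $y\ne z$, the distance between $y^*$ and $z^*$ is $d^*(y,z):=d(y,z)+2$.

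Following Naor and Rabani (2017), we use a transportation space as the target. Let $E$ consist of the signed measures on $\Omega$ of total mass zero, with norm
$$\|\mu\|=\sup\{\langle\varphi,\mu\rangle:\varphi\text{ is 1-Lipschitz for }d^*\}.$$
Fix $o\in\Omega$. The map $f(y^*)=\delta_y-\delta_o$ is 1-Lipschitz. Let $K=K(\Omega)$ be the least Lipschitz constant of an extension $\tilde f:\mathcal X\to E$, so that $K(\Omega)\le\operatorname{ae}(|\Omega|)$.

The weights $\omega_y=\tilde f(y)+\delta_o$ sum to one and satisfy
$$\|\omega_y-\omega_z\|\le Kd(y,z),\qquad \|\omega_y-\delta_y\|\le K,\qquad \sum_z|\omega_y(z)|\le K+1.\tag{2}$$
The last inequality follows from the second, since every function with values in $[-1,1]$ is 1-Lipschitz for $d^*$. This description of extensions is standard; see Ambrosio and Puglisi (2020).

### 2.2. Stages

Let $T\ge8$ be a power of two and let $S$ be a finite set of at least $T^2$ labels. Write $\rho_Y$ for the distance in a graph $Y$, which may be infinite.

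A *stage* over a finite graph $Y$ consists of a finite set $V$, a finite graph $Y'$, a map $\pi:V\to Y'$, and involutions $y\mapsto ys$, $s\in S$, of $Y\times V$ that fix the first coordinate. We regard $\rho_Y$ and $\pi$ as defined on $Y\times V$ through the two coordinates. There are two kinds of *moves* on $Y\times V$. A *hop* replaces $y$ by $ys$. A *shift* moves the first coordinate along an edge of $Y$ and fixes the second.

We require sets $A(y,s)\subset Y\times V$ such that the following conditions hold for all $y$ and $s$.

**(A1)** The vertices $\pi(y)$ and $\pi(ys)$ are equal or adjacent in $Y'$.

**(A2)** If $\rho_Y(y,z)\ge T$ and $\rho_{Y'}(\pi(y),\pi(z))\le2T$, then $z\in A(y,s)$ for all but at most $|S|/T^2$ labels $s$.

**(A3)** No sequence of at most $T/4$ moves leads from $A(y,s)$ to $A(ys,s)$.

One may read $z\in A(y,s)$ as saying that the hop from $y$ to $ys$ leads away from $z$. Condition (A2) says that almost all hops do so, as in the flows that witness nonamenability (Block and Weinberger, 1992). Condition (A3) says that $z$ must move far to reverse the orientation of an edge.

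### 2.3. Towers of stages

Let $B$ be a finite group generated by involutions indexed by $S$. Assume that no nonempty reduced word of length less than $10T$ is trivial in $B$. Here *reduced* means that consecutive letters differ.

Let $V_0=B$, let $Y_0$ be its Cayley graph and let $\pi_0$ be the identity. Put $J=\log_2T$. A *tower* is a sequence of stages $(V_i,Y_i,\pi_i)$ over $Y_{i-1}$, $1\le i\le J$.

Set $\Omega=V_0\times\cdots\times V_J$. An *$i$-hop* changes only the coordinate $y_i$. For $i=0$ it multiplies $y_0$ on the right by a generator. For $i\ge1$ it applies a hop of the $i$th stage to $(\pi_{i-1}(y_{i-1}),y_i)$. Give $i$-hops length $2^i/T$, and let $d$ be the minimum of $T$ and the shortest path distance. Layered graphs with increasing edge lengths also underlie the examples of Schwartz and Tur (2021) and Chen and Zhu (2026).

**Proposition 1.** *Every tower satisfies $K(\Omega)+1\ge T/(11\log_2T+12)$.*

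*Proof.* Put $\rho_i(y,z)=\rho_{Y_i}(\pi_i(y_i),\pi_i(z_i))$ and $\chi_i=\min\{1,(2-\rho_i/T)_+\}$. By (A1), an $i$-hop in either variable changes $\chi_i$ by at most $1/T$, and other hops do not change it. Hence $\chi_i$ is $2^{-i}$-Lipschitz in each variable. Define
$$p_0=\chi_0\cdots\chi_J,\qquad p_i=(1-\chi_{i-1})\chi_i\cdots\chi_J\quad(1\le i\le J).$$
Then $\sum_ip_i=\chi_J$, and $p_i$ is $4\cdot2^{-i}$-Lipschitz in each variable.

Fix $i$ and write $ys$ for the $i$-hop with label $s$. For $i\ge1$, pull the sets $A(y,s)$ back to $\Omega$. Only $(i-1)$-hops and $i$-hops affect $(\pi_{i-1}(y_{i-1}),y_i)$, and each causes at most one move. So (A3) gives
$$d^*(A(y,s),A(ys,s))\ge2^i/8.\tag{3}$$
For $i=0$, let $A(y,s)$ consist of all $z$ with $z_0=y_0w$ for a reduced word $w$ of length at most $2T$ that does not start with $s$. This set is disjoint from $A(ys,s)$, so (3) holds again. In both cases, $p_i(y,z)\ne0$ implies $z\in A(y,s)$ for all but a fraction $T^{-2}$ of the labels.

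Let
$$\theta_{y,s}(z)=\big(1-8\cdot2^{-i}d^*(z,A(y,s))\big)_+-\big(1-8\cdot2^{-i}d^*(z,A(ys,s))\big)_+ .$$
This function is bounded by one in absolute value, is $16\cdot2^{-i}$-Lipschitz for $d^*$, and equals one on $A(y,s)$. Moreover, $\theta_{ys,s}=-\theta_{y,s}$.

Choose $y$ and $s$ independently and uniformly, and write $p_y=p_i(y,\cdot)$. By (2),
$$\mathbb E\langle p_y,\omega_y\rangle\le\mathbb E\langle p_y\theta_{y,s},\omega_y\rangle+2(K+1)/T^2.$$
The pairs $(y,s)$ and $(ys,s)$ have the same distribution, and $|p_y-p_{ys}|\le1/T$. Therefore
$$2\,\mathbb E\langle p_y\theta_{y,s},\omega_y\rangle=\mathbb E\langle p_y\theta_{y,s},\omega_y-\omega_{ys}\rangle+\mathbb E\langle(p_y-p_{ys})\theta_{y,s},\omega_{ys}\rangle\le\frac{20K}T+\frac{K+1}T.$$
It follows that $\mathbb E\langle p_i(y,\cdot),\omega_y\rangle\le11(K+1)/T$ for every $i$. On the other hand, $\chi_J(y,y)=1$, so (2) gives $\langle\chi_J(y,\cdot),\omega_y\rangle\ge1-K/T$. Summing over $i$ proves the claim. ∎

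## 3. Asymptotic analysis

### 3.1. Growth of the extension constant

To apply Proposition 1 we need small stages that can be iterated.

**Theorem 3.1.** *Fix an integer $n\ge5$. For every sufficiently large power of two $T$, there are $S$ and $B$ as in Section 2 and a class $\mathcal G$ of finite graphs such that:*

1. *the Cayley graph of $B$ belongs to $\mathcal G$, and $\log|B|\le C_nT\log T$;*
2. *every $Y\in\mathcal G$ admits a stage $(V,Y',\pi)$ with $Y'\in\mathcal G$ and $\log|V|\le C_nT^{1+12/n}\log^2T$.*

The proof is in the Supplementary Material. Our main result follows from it.

**Theorem 3.2.** *For every $\varepsilon>0$ and all sufficiently large $N$, there is a metric space $\Omega$ with at most $N$ points such that $K(\Omega)\ge(\log N)^{1-\varepsilon}$. Consequently,*
$$\operatorname{ae}(N)=(\log N)^{1-o(1)}.$$

*Proof.* Choose $n\ge5$ with $n/(n+13)>1-\varepsilon$. Let $T$ be the largest power of two with $T^{1+13/n}\le\log N$. Applying Theorem 3.1 $J$ times gives a tower with
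$$\log|\Omega|=O_n(T^{1+12/n}\log^3T)\le\log N$$
for large $N$. Proposition 1 gives the lower bound. The matching upper bound is in (1). ∎

We describe the idea of Theorem 3.1 informally. A point of $V$ consists of an element of $B$ and several arrays of polynomials in a variable $t$. A typical hop raises the degree of the difference between two points, and this orients the edges.

The difficulty is that a few moves can alter the leading coefficients. We therefore measure the degree after discarding two kinds of error: those produced by short sequences of moves, and those annihilated by a low-degree form in $n+1$ auxiliary variables.

In $T$ moves one can visit only about $T/L$ separate branches of length $L$ in a tree. A form of degree about $(T/L)^{1/n}$ can vanish on all of them. Hence, up to a factor $T^{O(1/n)}$, arrays with $T/L$ entries of degree $L$ suffice at depth $L$. We use one array for each dyadic depth. The last has so few entries that its top coefficients define a new graph in $\mathcal G$.

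### 3.2. Consequences

An instance of 0-extension consists of a finite set with nonnegative weights $c(x,x')$ on pairs, and a metric on a subset of terminals. The metric relaxation $\mathrm{MET}$ minimizes $\sum c(x,x')\delta(x,x')$ over all semimetrics $\delta$ that extend the terminal metric. The earthmover relaxation $\mathrm{EM}$ requires in addition that $\delta(x,x')=W_1(\omega_x,\omega_{x'})$. Here the $\omega_x$ are probability measures on the terminals, and $\omega_x=\delta_x$ if $x$ is a terminal.

**Theorem 3.3.** *For every $\varepsilon>0$ and all sufficiently large $N$, the following hold.*

1. *There is a metric space with doubling constant at most $N$ from which Banach-space-valued Lipschitz extension loses a factor of at least $(\log N)^{1-\varepsilon}$.*
2. *There are finite metric spaces $\Omega^*\subset\mathcal X$ with $|\Omega^*|\le N$ for which every linear extension operator on real Lipschitz functions has norm at least $(\log N)^{1-\varepsilon}$.*
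3. *Some instance of 0-extension with at most $N$ terminals has $\mathrm{EM}\ge(\log N)^{1-\varepsilon}$ and $\mathrm{MET}\le1$.*

*Proof.* Take $\Omega$ from Theorem 3.2. A space with at most $N$ points has doubling constant at most $N$, which gives the first claim.

A linear extension operator of finite norm $K$ preserves constants. It therefore has the form $\varphi\mapsto\langle\varphi,\omega_x\rangle$ with weights summing to one. Then $x\mapsto\omega_x-\delta_o$ is a $K$-Lipschitz extension of $f$, which gives the second claim.

For the third, every feasible earthmover solution on $\mathcal X$ satisfies
$$\max_{x\ne x'}\frac{W_1(\omega_x,\omega_{x'})}{d_{\mathcal X}(x,x')}\ge K(\Omega).$$
These ratios are convex in $\omega$. By the minimax theorem, there is a probability distribution $p$ on pairs under which their mean is at least $K(\Omega)$ for every $\omega$. Take $c=p/d_{\mathcal X}$. ∎

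All three exponents are optimal. For the first, Lee and Naor (2005) prove extension with loss $O(\log N)$ from spaces of doubling constant $N$. For the second, apply (1) to the canonical map into the transportation space. For the third, Fakcharoenphol et al. (2003) round the metric relaxation with loss $O(\log N/\log\log N)$.

## 4. Discussion

Theorem 3.2 determines the exponent of $\operatorname{ae}(N)$, but not its exact order. Our construction loses a factor $T^{O(1/n)}$, and it remains open whether $\operatorname{ae}(N)\asymp\log N/\log\log N$. The proof also uses the freedom to choose both the metric space and the target. It does not settle the corresponding questions for Euclidean domains or for the target $\ell_1$.

## Supplementary Material: Proof of Theorem 3.1

Throughout, $T$ is sufficiently large and constants in $O(\cdot)$ depend only on $n$.

### S.1. Parameters and substitutions

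Put
$$\lambda=\lceil T^{2/n}\rceil,\qquad q=T^{8n^2},\qquad H=T\lambda^3,\qquad L_m=2^{m+5}\lambda\quad(m\ge0).$$
Let $r$ be the least integer with $L_r\ge H$. For $1\le m\le r$, put
$$a_m=\lceil(H/L_m)^{1/n}\rceil,\qquad j_m=8(n+1)a_m,\qquad D_m=(2n+3)j_m,$$
$$\kappa_m=2\lambda L_m,\qquad k_m=\kappa_m+\lambda L_{m-1},\qquad \bar k_m=4\lambda L_m.$$
Then $r=O(\log T)$, $a_r=1$ and $H\le a_m^nL_m=O(H)$. Since $n\ge5$, we have $D_m=O((T\lambda^2)^{1/n})=o(\lambda)$. In particular,
$$7j_m\le D_m\le\lambda/2.$$
Let $\mathcal G$ be the class of graphs with at most $q^{T\lambda^4}$ vertices and all degrees at most $q^{\lambda^4}$.

Let $\mathbb F$ be the field with $q$ elements, which has characteristic two. Choose $\mathbb F_0\subset\mathbb F$ of size $T^4$ and put $S=\mathbb F_0^n$. Add two further points of $\mathbb F^n$ to obtain $S^+$. For $s\in S^+$, put $\alpha_s=(1,s)$.

Choose linear forms $\ell_s$ in $X=(X_0,\dots,X_n)$ such that $\ell_s(\alpha_{s'})=0$ exactly when $s=s'$, and such that any $n+1$ of them are independent. This can be done one label at a time. Within the $n$-dimensional space of forms vanishing at $\alpha_s$, one must avoid the forms vanishing at another $\alpha_{s'}$ and the spans of at most $n$ earlier forms. Each of these cuts out a proper subspace, since earlier forms do not vanish at $\alpha_s$. There are fewer than $q$ such subspaces, so they do not cover the space.

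Choose distinct $\gamma_s\in\mathbb F$, and put $\beta_s=(1,\gamma_s)$ and $\mu_s(Z)=\gamma_sZ_0+Z_1$. Define the involutions
$$g_s(X,Z)=\big(X+t\,\ell_s(X)\alpha_s,\ Z+t^\lambda\mu_s(Z)\beta_s\big).$$
Let $g_s^X$ and $g_s^Z$ be the commuting involutions that change only $X$ and only $Z$.

For a nonempty reduced word $w=s_1\cdots s_l$, put $|w|=l$ and $g_w=g_{s_1}\circ\cdots\circ g_{s_l}$. The $X$-part of $g_w$ has degree $l$ in $t$, and its leading coefficient is a nonzero multiple of the rank-one matrix $\alpha_{s_1}\ell_{s_l}$. Likewise, the $Z$-part has degree $\lambda l$, with leading coefficient a nonzero multiple of $\beta_{s_1}\mu_{s_l}$.

Let $B$ be generated by the matrices $I+t\beta_s\mu_s$, $s\in S$, over $\mathbb F[t]/(t^{10T})$. The same computation shows that nonempty reduced words of length less than $10T$ are nontrivial; compare Margulis (1982). Since $|B|\le q^{40T}$, the first assertion of Theorem 3.1 holds.

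The *level* $\operatorname{lv}$ of a vector or polynomial with coefficients in $\mathbb F[t,t^{-1}]$ is the largest exponent of $t$ in it, with $\operatorname{lv}0=-\infty$. A *form* will mean a nonzero homogeneous polynomial $P$ in $X$ with such coefficients. Its *degree* refers to $X$, and $\bar P$ denotes its leading coefficient in $t$. For a form of degree $j$, define
$$\nu_w(P)=\operatorname{lv}P+j|w|-\operatorname{lv}(P\circ g_w).$$

**Lemma S.1.** *Let $P$ be a form of degree $j$.*

1. *We have $\nu_w(PP')=\nu_w(P)+\nu_w(P')$. If $ww'$ is reduced, then $0\le\nu_{ww'}(P)-\nu_w(P)\le2j|w'|$.*
2. *If $\bar P(\alpha_s)\ne0$, then $\nu_w(P)=0$ for all $w$ starting with $s$.*
3. *If $\bar P(\alpha_s)\ne0$, then $P\circ g_s$ has level $\operatorname{lv}P+j$ and leading coefficient $\bar P(\alpha_s)\ell_s^j$. Thus $\nu_w(P\circ g_s)=0$ for all $w$ not starting with $s$.*
4. *For each nonempty $w$ there is $\xi_w\in\mathbb F[t]^{n+1}$, independent of $P$, such that $P(\xi_w)=0$ implies $\nu_w(P)\ge|w|$.*

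*Proof.* Levels add under multiplication, and the involution $g_s$ changes the level of a form by at most $j$. This gives (1). Assertions (2) and (3) follow from the leading coefficient of $g_w$.

For (4), the $2\times2$ minors of $I+t\alpha_s\ell_s$ have degree at most one. By Cauchy–Binet, those of the $X$-part of $g_w$ have degree at most $|w|$. Choose an entry of degree $|w|$ and let $\xi_w$ be its column. Eliminating with this entry gives
$$g_wX=c(X)\xi_w+e(X),$$
where $c$ and $e$ are linear and their coefficients are rational functions of degree at most zero. If $P(\xi_w)=0$, every remaining term of $P\circ g_w$ contains at most $j-1$ factors from $\xi_w$. ∎

### S.2. Functionals and their transport

For $1\le m\le r$, consider the polynomials over $\mathbb F[t,t^{-1}]$ that are homogeneous of degree $D_m$ in $X$ and of degree one in $Z$. A *functional* is an $\mathbb F[t,t^{-1}]$-linear map $x$ from these polynomials to $\mathbb F[t,t^{-1}]^{\lambda^2}$. Its level is the largest level of its values on monomials in $(X,Z)$. Define
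$$(g_wx)(Q)=x(Q\circ g_w),\qquad (Px)(Q)=x(PQ),\qquad \operatorname{lv}_Px=\operatorname{lv}(Px)-\operatorname{lv}P.$$
Here $Px$ acts on polynomials of $X$-degree $D_m-\deg P$.

We use without comment that $\operatorname{lv}_P(x+x')\le\max(\operatorname{lv}_Px,\operatorname{lv}_Px')$ and $\operatorname{lv}_{PP'}x\le\operatorname{lv}_Px$. If $Q$ is a monomial on which $Px$ acts, then $\operatorname{lv}(Q\circ g_w)\le(\lambda+D_m-\deg P)|w|$. Hence
$$\operatorname{lv}_P(g_wx)\le\operatorname{lv}x+(\lambda+D_m)|w|-\nu_w(P),\tag{S.1}$$
$$\operatorname{lv}_{P\circ g_s}(g_sx)\le\operatorname{lv}_Px+2\lambda.\tag{S.2}$$

Let $M_m$ be the $\mathbb F$-space of functionals whose values on monomials are polynomials in $t$ of degree less than $\bar k_m+2\lambda$. Let $M_m^-$ be its subspace of elements of level at most $\bar k_m$. Let $\hat g_s$ be the action of $g_s$ on $M_m$ modulo $t^{\bar k_m+2\lambda}$. It is an involution and agrees with $g_s$ on $M_m^-$.

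Put $M_0=\mathbb F^{T\lambda^5}$ and $M_0^-=\{0\}$, and let $\hat g_s$ act trivially on $M_0$. For $M=M_0\oplus\cdots\oplus M_r$ we have
$$\dim M=O\Big(T\lambda^5+\sum_m\lambda^2a_m^n\cdot\lambda L_m\Big)=O(T\lambda^6\log T).$$

We now couple consecutive components. For $s\in S$ and $1\le m\le r$, let $\Psi_{s,m}$ be an $\mathbb F$-linear map from $M_{m-1}/M_{m-1}^-$ to the elements of $M_m$ of level at most $k_m+1-\lambda$. Put $\Theta_{s,m}=g_s^X\Psi_{s,m}$, viewed as a map on $M_{m-1}$. Since $g_s\Theta_{s,m}=g_s^Z\Psi_{s,m}$,
$$\operatorname{lv}(\Theta_{s,m}v)\le k_m,\qquad \operatorname{lv}(g_s\Theta_{s,m}v)\le k_m+1.\tag{S.3}$$
These maps form a strictly triangular operator $\Theta_s$ on $M$. Define
$$U_s=(I+\Theta_s)^{-1}\hat g_s(I+\Theta_s),\qquad U_w=U_{s_1}\cdots U_{s_l}.$$
Then $U_s^2=I$, and $x'=U_sx$ satisfies $x_0'=x_0$ and
$$x_m'=\hat g_sx_m+g_s\Theta_{s,m}x_{m-1}+\Theta_{s,m}x_{m-1}'.\tag{S.4}$$

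**Lemma S.2.** *The maps $\Psi_{s,m}$ can be chosen with the following property. For every $m\ge1$, $x\in M_m^-$ and $v\in M_{m-1}\setminus M_{m-1}^-$, at most $3\dim M$ labels $s\in S$ admit a form $P$ of degree at most $3j_m$ with*
$$\operatorname{lv}_P\big(g_s(x+\Theta_{s,m}v)\big)\le k_m.$$

*Proof.* Choose the maps independently and uniformly. Fix $m,x,v,s$ and write $j=j_m$. Then $\psi=\Psi_{s,m}v$ is uniform.

Suppose that two values $\psi,\psi'$ satisfy the inequality, with forms $P,P'$. Then $\operatorname{lv}_{PP'}(g_s^Z(\psi+\psi'))\le k_m$. Let $\zeta$ be the coefficient of $t^{k_m+1-\lambda}$ in $\psi+\psi'$. Since $Z_0\circ g_s=Z_0+t^\lambda\mu_s$, the map $\zeta$ vanishes on all multiples of $\overline{PP'}\mu_s$. Hence it vanishes on all multiples of $G\mu_s$, for some nonzero form $G$ over $\mathbb F$ of degree $6j$.

There are at most $q^{6^n\binom{j+n}n}$ choices of $G$. Each imposes at least $\lambda^2\binom{j+n}n$ independent linear conditions on $\zeta$, because $D_m\ge7j$. So the label $s$ admits a suitable $P$ with probability at most $1/q$.

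These events are independent over $s$, and $|S|\le\sqrt q$. The probability that $3\dim M$ of them occur is at most $q^{-(3/2)\dim M}$. A union bound over the at most $rq^{\dim M}$ triples $(m,x,v)$ completes the proof. ∎

Fix such maps from now on.

### S.3. Configurations

Fix $Y\in\mathcal G$. Let $w_*$ be a reduced word of length $L_0+1$ in the two labels of $S^+\setminus S$. For a reduced word $w$ in $S$, put $w^+=ww_*$.

For $u\in B$ and $\eta\in Y$, we shall choose $\iota(\eta)\in M_0$ and $\varphi_{u,\eta,m}\in M_m$ of level at most $\kappa_m$. Put
$$\Phi_u(\eta)=\big(\iota(\eta),\,g_{w_*}\varphi_{u,\eta,1},\dots,g_{w_*}\varphi_{u,\eta,r}\big)\in M.$$
By (S.1), its $m$th component has level at most $3\lambda L_m$.

A *configuration* is a finite set $c$ of pairs $(w,e)$, where $w$ is a reduced word in $S$ and $e$ is an edge of $Y$. Configurations are added by symmetric difference. The value of $c$ at $u\in B$ is
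$$[c]^u=\sum_{(w,\{\eta,\eta'\})\in c}U_w\big(\Phi_{uw}(\eta)+\Phi_{uw}(\eta')\big).$$
We omit $u$ when it is fixed. Borrowing the language of lamplighter groups, call $w$ *lit* if some vertex of $Y$ lies on an odd number of the edges paired with $w$. Only lit words contribute to the value.

A configuration is *short* if it has at most $T/4$ pairs, its edges lie on one walk in $Y$ of length at most $T/4$, and its words lie in a prefix-closed set of size at most $3T$. It is *moderate* if it is a sum of at most six configurations that satisfy these conditions with $4T$ in place of $3T$.

There are $q^{O(T\lambda^4)}$ moderate configurations. Indeed, each summand is determined by a walk in $Y$, a depth-first traversal of its set of words, and at most $T/4$ choices among at most $T^2$ pairs. Distinct words of a moderate configuration represent distinct elements of $B$.

Define
$$h_m(w,P)=\kappa_m+(\lambda+D_m)|w^+|-\nu_{w^+}(P).$$

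**Lemma S.3.** *Suppose all lit words of $c$ satisfy $|w^+|\le L_m$. Then $[c]_m\in M_m^-$. If $m\ge1$ and $\deg P\le3j_m$, then*
$$\operatorname{lv}_P[c]_m\le\max_{w\text{ lit}}h_m(w,P).$$

*Proof.* For $m=0$ no word is lit. For $m\ge1$ it suffices to treat
$$x=U_w(x_0,g_{w_*}\varphi_1,\dots,g_{w_*}\varphi_r),\qquad \operatorname{lv}\varphi_i\le\kappa_i.$$
We use induction on $m$.

Expand (S.4) along $w$. Modulo $t^{\bar k_m+2\lambda}$, the component $x_m$ is $g_{w^+}\varphi_m$ plus one term $g_vE_v$ for each proper prefix $v$ of $w$, where $\operatorname{lv}E_v\le k_m+1$. The first term is bounded as required by (S.1).

If $|w^+|-|v|\le L_{m-1}$, then $m\ge2$, and by induction both arguments of $\Theta$ in $E_v$ lie in $M_{m-1}^-$. So $E_v=0$. Otherwise, (S.1), Lemma S.1(1) and $2\deg P\le D_m$ give
$$\operatorname{lv}_P(g_vE_v)\le h_m(w,P)+k_m+1-\kappa_m-\lambda(|w^+|-|v|)\le h_m(w,P).$$
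Finally, $h_m(w,1)\le\bar k_m$, so none of these terms is truncated and $x_m\in M_m^-$. ∎

The next lemma is a converse for random choices of $\Phi$. It produces an auxiliary form by counting dimensions, as in Siegel's lemma or in algebraic list decoding (Sudan, 1997). The essential point is that this form has degree only $2a_m$, a small fraction of $j_m$.

**Lemma S.4.** *The elements $\iota(\eta)$ and $\varphi_{u,\eta,m}$ can be chosen so that the following hold for every $u\in B$.*

1. *If $\rho_Y(\eta,\eta')\ge T$ and $b$ is a sum of two short configurations, then $\iota(\eta)+\iota(\eta')+[b]_0\ne0$.*
2. *Let $m\ge1$, $k\ge k_m$ and $\deg P\le2j_m$. Let $c$ be moderate, with $|w^+|\le L_m$ for all lit words. If $\operatorname{lv}_P[c]_m\le k$, then some form $R$ of degree $2a_m$ satisfies $h_m(w,PR)\le k-4\lambda$ for all lit words $w$.*

*Proof.* Choose all elements independently and uniformly.

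In (1), the at most $T/2$ edges of $b$ cannot connect $\eta$ to $\eta'$. So the expression is the sum of $\iota$ over a nonempty set of vertices, and it vanishes with probability $q^{-T\lambda^5}$. A union bound shows that (1) fails with probability $o(1)$.

For (2), we may assume that $\operatorname{lv}P=0$. We may also assume that $k<\bar k_m+4\lambda$, since otherwise any $R$ works. Let $\mathcal O$ be the $\mathbb F$-space of polynomials of bidegree $(D_m-\deg P,1)$ and level at most zero. Put
$$\mathcal I=\{Q\in\mathcal O:\operatorname{lv}((PQ)\circ g_{w^+})\le k-\kappa_m\text{ for all lit }w\},\qquad \tau=L_{m-1}/8.$$

*Step 1: bounding the codimension.* Condition on $\iota$ and on all $\varphi_{\cdot,\cdot,m'}$ with $m'<m$. Then $[c]_m$ is a constant plus $\sum_{w\text{ lit}}g_{w^+}\varphi_w$. The $\varphi_w$ are independent and uniform among the elements of $M_m$ of level at most $\kappa_m$.

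The event $\operatorname{lv}_P[c]_m\le k$ prescribes, for every $Q\in\mathcal O$, the coefficient of $t^{k+1}$ in
$$\sum_{w\text{ lit}}\varphi_w\big((PQ)\circ g_{w^+}\big).$$
We have $\operatorname{lv}((PQ)\circ g_{w^+})\le2\lambda L_m\le k$. So this coefficient vanishes identically in $(\varphi_w)$ exactly when $Q\in\mathcal I$. The $\lambda^2$ coordinates are independent, and the event therefore has probability at most $q^{-\lambda^2\operatorname{codim}\mathcal I}$.

Deleting from $P$ all terms of level at most $-\bar k_m$ changes neither $\mathcal I$ nor, by Lemma S.3, the event. Hence the number of tuples $(u,c,m,k,P)$ to consider, for a given $m$, is
$$q^{O(T\lambda^4+\lambda L_ma_m^n)}=q^{O(T\lambda^4)}.$$
On the other hand, $\lambda^2\tau\binom{a_m+n}n\ge T\lambda^5/(16\,n!)$. With probability $1-o(1)$, every tuple satisfying the hypotheses of (2) therefore has
$$\operatorname{codim}\mathcal I<\tau\binom{a_m+n}n.\tag{S.5}$$

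*Step 2: a first auxiliary form.* The homogeneous polynomials $R_1$ of degree $a_m$ in $X$ whose $t$-exponents lie in $(-\tau,0]$ form a space of dimension $\tau\binom{a_m+n}n$. By (S.5), some nonzero $R_1$ satisfies
$$R_1X_0^{D_m-\deg P-a_m}Z_0\in\mathcal I.$$
Since $\operatorname{lv}(X_0\circ g_{w^+})=|w^+|$ and $\operatorname{lv}(Z_0\circ g_{w^+})=\lambda|w^+|$, this says that
$$h_m(w,PR_1)\le k-\operatorname{lv}R_1\le k+\tau$$
for every lit $w$.

*Step 3: a second auxiliary form.* Let $\mathcal W$ be the set of prefixes of length $2\tau$ of those $w^+$ for which $w$ is lit and $|w^+|\ge4\tau$. The words $w^+$ have $O(T\lambda)$ prefixes in total. Each member of $\mathcal W$ has $2\tau$ continuations among these, and different members have different continuations. So
$$|\mathcal W|=O(T\lambda/L_m)<\binom{a_m+n}n.$$
By linear algebra over $\mathbb F(t)$, some form $R_2$ of degree $a_m$ vanishes at $\xi_v$ for all $v\in\mathcal W$. Put $R=R_1R_2$.

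If $|w^+|\ge4\tau$, Lemma S.1 gives $\nu_{w^+}(R_2)\ge2\tau$, so $h_m(w,PR)\le k-\tau\le k-4\lambda$. For the remaining lit words,
$$h_m(w,PR)\le\kappa_m+6\lambda\tau=k_m-2\lambda\tau\le k-4\lambda.\qquad∎$$

Fix such a choice. A *type* is a pair of integers $(i,k)$ with $1\le i\le r$ and $k\ge k_i$. Given a type, write $k^{(i)}=k$, and $k^{(m)}=k_m$ for $m>i$.

**Lemma S.5.** *Let $(i,k)$ be a type and let $c$ be moderate. Suppose that for each $m\ge i$ there is a form $P_m$ of degree at most $2j_m$ with $\operatorname{lv}_{P_m}[c]_m\le k^{(m)}+2\lambda$. Then there are forms $R_m$ of degree $2a_m$ such that*
$$h_m(w,P_mR_m)\le k^{(m)}-2\lambda\qquad(m\ge i,\ w\text{ lit}).$$
*All lit words satisfy $|w^+|\le L_i$. If $k=k_i$, they satisfy $|w^+|\le L_{i-1}$.*

*Proof.* We descend from $m=r$, where $|w^+|\le4T+L_0+1\le L_r$. Once $|w^+|\le L_m$ is known, Lemma S.4 supplies $R_m$. By Lemma S.1(1),
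$$h_m(w,P_mR_m)\ge\kappa_m+\lambda|w^+|.$$
If $k^{(m)}=k_m$, this forces $|w^+|\le L_{m-1}$, and the descent continues. ∎

### S.4. Almost every hop leads outward

A *description* of $x\in M$ at $u$, of type $(i,k)$, consists of a sum $b$ of two short configurations and forms $P_m$ of degree at most $j_m$, $m\ge i$. We require that $\tilde x=x+[b]^u$ satisfy
$$\tilde x_m\in M_m^-,\qquad \operatorname{lv}_{P_m}\tilde x_m\le k^{(m)}\qquad(m\ge i).$$
The description *avoids* $s\in S$ if no word of $b$ starts with $s$ and $\bar P_m(\alpha_s)\ne0$ for all $m\ge i$.

Order types lexicographically. A description of one type gives a description of every larger type, and this preserves avoidance.

Call $x$ *regular* at $u$ if it has a description there and $x_0+[b]_0\ne0$ for every sum $b$ of two short configurations. Let $(i,k)$ be the least type of a description of such an $x$. Call $s$ *exceptional* for $x$ if there is a short configuration $c$ such that $U_s(x+[c]^u)$ has a description at $us$, of type $(i,k)$, that avoids $s$.

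**Lemma S.6.** *A regular element has at most $3\dim M$ exceptional labels.*

*Proof.* Fix a description $(b,(P_m))$ of least type $(i,k)$, and put $\tilde x=x+[b]$. For each exceptional $s$, let $c_s$ be the short configuration and $(b_s',(P_{s,m}'))$ the description in the definition.

Let $sb_s'$ be obtained by prefixing $s$ to every word of $b_s'$. The resulting words are reduced, and $[sb_s']^u=U_s[b_s']^{us}$. Put
$$e_s=c_s+sb_s',\qquad x^s=x+[e_s],\qquad P_{s,m}=P_{s,m}'\circ g_s.$$
Then $U_sx^s=U_s(x+[c_s])+[b_s']^{us}$. For $m\ge i$ we therefore have
$$(U_sx^s)_m\in M_m^-,\qquad \operatorname{lv}_{P_{s,m}'}(U_sx^s)_m\le k^{(m)}.\tag{S.6}$$
Apply $U_s$ once more. By (S.2)–(S.4),
$$\operatorname{lv}_{P_{s,m}}x_m^s\le k^{(m)}+2\lambda.$$

Lemma S.5 thus applies to $b+e_s$ with the forms $P_mP_{s,m}$. For exceptional $s,s'$, it also applies to $e_s+e_{s'}$ with the forms $P_{s,m}P_{s',m}$. Since $x^s=\tilde x+[b+e_s]$, the first application and Lemma S.3 show that $x_m^s\in M_m^-$ for $m\ge i$.

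*Case 1: $k=k_i$.* The vector $v=\tilde x_{i-1}$ does not lie in $M_{i-1}^-$. For $i=1$ this is regularity. For $i>1$, we would otherwise obtain a description of type $(i-1,\bar k_{i-1})$ by taking $P_{i-1}=1$.

Let $s$ be exceptional. Lemmas S.5 and S.3 give $[b+e_s]_{i-1}\in M_{i-1}^-$, together with a form $R_i$ of degree $2a_i$ such that
$$\operatorname{lv}_{P_iP_{s,i}R_i}[b+e_s]_i\le k_i-2\lambda.$$
By (S.4),
$$g_s(\tilde x_i+\Theta_{s,i}v)=(U_sx^s)_i+g_s[b+e_s]_i+\Theta_{s,i}(U_sx^s)_{i-1}.$$
The form $P=(P_iP_{s,i}R_i)\circ g_s$ is a multiple of $P_{s,i}'$ and has degree at most $3j_i$. The three terms on the right have $\operatorname{lv}_P\le k_i$, by (S.6), (S.2) and (S.3), respectively. Lemma S.2 now bounds the number of exceptional labels by $3\dim M$.

*Case 2: $k>k_i$.* We show that there are at most $2n+2$ exceptional labels. Suppose instead that $s_0,\dots,s_{2n+2}$ are exceptional. We shall construct a description of type $(i,k-1)$.

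The term $g_s\Theta_{s,m}x_{m-1}^s$ vanishes for $m>i$, and has level at most $k_i+1\le k$ for $m=i$. Thus (S.3), (S.4) and (S.6) give
$$\operatorname{lv}_{P_{s,m}'}(g_sx_m^s)\le k^{(m)}\qquad(m\ge i).\tag{S.7}$$

Let $c^*$ consist of the pairs of $c_{s_0}$ whose words do not start with $s_0$, and the pairs of $c_{s_1}$ whose words do. It is a sum of two short configurations. Put $x^*=x+[c^*]$.

For each $s\in\{s_1,\dots,s_{2n+2}\}$, apply Lemma S.5 to $e_s+e_{s_0}$ and to $e_s+e_{s_1}$. Let $R_m^*$ be the product of the resulting $4(n+1)$ forms. Its degree is $8(n+1)a_m=j_m$.

On words not starting with $s_0$, the configuration $e_s+c^*$ agrees with $e_s+e_{s_0}$, and $\nu_{w^+}(P_{s_0,m})=0$ by Lemma S.1(3). On words starting with $s_0$, it agrees with $e_s+e_{s_1}$, and $\nu_{w^+}(P_{s_1,m})=0$. So every lit word of $e_s+c^*$ satisfies
$$|w^+|\le L_i,\qquad h_m(w,P_{s,m}R_m^*)\le k^{(m)}-2\lambda.$$
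By Lemma S.3, for $m\ge i$,
$$x_m^*\in M_m^-,\qquad \operatorname{lv}_{P_{s,m}R_m^*}(x_m^*+x_m^s)\le k^{(m)}-2\lambda.\tag{S.8}$$

Fix $m\ge i$ and drop it from the subscripts. For a monomial $Q$ in $X$ of degree $D-j-\deg P_s$, consider
$$G=R^*P_s\,(Z_0\circ g_s)\,Q.$$
Its level is $\operatorname{lv}R^*+\operatorname{lv}P_s+\lambda$, and $G\circ g_s=P_s'Z_0\cdot((R^*Q)\circ g_s)$. Since $x^s(G)=(g_sx^s)(G\circ g_s)$, inequality (S.7) gives
$$\operatorname{lv}x^s(G)\le k^{(m)}+\operatorname{lv}P_s'+\operatorname{lv}R^*+D<k^{(m)}+\operatorname{lv}G.$$
Here we used $\operatorname{lv}P_s'\le\operatorname{lv}P_s$ and $D<\lambda$. By (S.8), the same strict bound holds for $x^*(G)$.

Suppose that $\operatorname{lv}_{R^*}x^*\ge k^{(m)}$, and let $\zeta\ne0$ be the leading coefficient of $R^*x^*$. It acts on polynomials over $\mathbb F$ of bidegree $((2n+2)j,1)$. By the strict bound and Lemma S.1(3), it vanishes on all multiples of $\ell_s^j\mu_s$, for $s=s_1,\dots,s_{2n+2}$. Any two of the $\mu_s$ span the linear forms in $Z$. Hence
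$$(\ell_s\ell_{s'})^j\zeta=0\qquad(s\ne s').$$

Split these labels into $n+1$ pairs and process the pairs $(s,s')$ in turn. If $\ell_s^j\zeta=0$, keep $\zeta$. Otherwise replace it by $\ell_s^j\zeta$, which is annihilated by $\ell_{s'}^j$. The outcome is a nonzero map on polynomials of $X$-degree at least $(n+1)j$ that is annihilated by the $j$th powers of $n+1$ independent linear forms. This is impossible, since every monomial of that degree in those forms is divisible by one of the powers.

Thus $\operatorname{lv}_{R_m^*}x_m^*\le k^{(m)}-1$ for all $m\ge i$. So $(c^*,(R_m^*))$ is a description of type $(i,k-1)$, contrary to minimality. ∎

### S.5. Construction of the stage

Let $V=B\times\{v\in M:v_0=0\}$. Then
$$\log|V|=O(T\lambda^6\log^2T)=O(T^{1+12/n}\log^2T).$$
For $y=(\eta,u,v)\in Y\times V$, put $x(y)=v+\Phi_u(\eta)$, and define
$$ys=\big(\eta,\ us,\ U_sx(y)+\Phi_{us}(\eta)\big).$$
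This is an involution of $Y\times V$, and $x(ys)=U_sx(y)$.

*The graph $Y'$ and condition (A1).* Put $k^\circ=\bar k_r-4T\lambda\ge3\lambda L_r$. Let $M^\circ\subset M_r$ consist of the elements of level at most $k^\circ$. The graph $Y'$ has vertex set $B\times(M_r/M^\circ)$. It joins $(u,x+M^\circ)$ to $(us,\hat g_sx+M^\circ)$ for all $u\in B$, $x\in M_r$ and $s\in S$.

Each power of $t$ contributes $O(\lambda^2)$ to $\dim M_r$, because $D_r=O(1)$. Also, $\hat g_s$ raises levels by at most $2\lambda$. So $Y'$ has $q^{O(T\lambda^3)}$ vertices and degrees $q^{O(\lambda^3)}$. Hence $Y'\in\mathcal G$.

Put $\pi(u,v)=(u,v_r+M^\circ)$. The space $M^\circ$ contains $\Phi_u(\eta)_r$, as well as the last two terms of (S.4) for $m=r$. This proves (A1).

*Condition (A2).* Let $y=(\eta,u,v)$ and $z=(\eta',u',v')$ satisfy the hypotheses of (A2). A path of length at most $2T$ in $Y'$ gives a reduced word $w$ with $u'=uw$ and $|w|\le2T$. It is the only reduced word of length less than $5T$ from $u$ to $u'$. Define
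$$\Delta(y,z)=x(y)+U_wx(z).$$

Transport $x(z)$ backward along the path by the maps $U_s$. By induction, after $l$ steps its $r$th component differs from a representative of the current vertex by an element of level at most $k^\circ+2\lambda l$. Therefore $\Delta(y,z)_r\in M_r^-$, and $\Delta(y,z)$ has a description of type $(r,\bar k_r)$. Its zeroth component is $\iota(\eta)+\iota(\eta')$. By Lemma S.4(1), it is regular at $u$.

Let $A(y,s)$ consist of those $z$ that satisfy the hypotheses of (A2) and the following two conditions:

- $\Delta(y,z)$ has a description of least type that avoids $s$;
- $s$ is not exceptional for $\Delta(y,z)$.

Fix $z$ and one description of least type. A nonzero polynomial of degree at most $j_m$ vanishes on at most a fraction $j_m/|\mathbb F_0|$ of $\mathbb F_0^n$ (Schwartz, 1980). Together with Lemma S.6, this bounds the number of labels with $z\notin A(y,s)$ by
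$$\frac T2+\frac{|S|}{T^4}\sum_mj_m+3\dim M\le\frac{|S|}{T^2}.$$

*Condition (A3).* Suppose that $z\in A(y,s)$ and $z'\in A(ys,s)$ are joined by at most $T/4$ moves. Moves are reversible. By symmetry, we may assume that the least type of $\Delta(ys,z')$ at $us$ is at most the least type of $\Delta(y,z)$ at $u$.

Follow the moves from $z$ to $z'$, appending the label of each hop to $w$ and reducing. Consider the vector $x(y)+U_wx(\cdot)$ along the way. A hop leaves it unchanged. A shift along an edge $e$ adds $[\{(w,e)\}]^u$ to it.

The visited words lie in a prefix-closed set of size at most $2T+1+T/4$. So the total change is $[c]^u$ for a short configuration $c$. By the uniqueness of the connecting word,
$$\Delta(ys,z')=U_s\big(\Delta(y,z)+[c]^u\big).$$
Since $z'\in A(ys,s)$, this vector has a description at $us$ that avoids $s$ and whose type is at most the least type of $\Delta(y,z)$. Hence $s$ is exceptional for $\Delta(y,z)$, which contradicts $z\in A(y,s)$.

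This proves (A3) and completes the proof of Theorem 3.1. ∎
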